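\documentclass{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1.}\enspace}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\val}{val}
\newcommand{\id}{\mathrm{id}}

\title{Extremal regular graphs for homomorphism counts:\\ no finite list and no algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The partition function of a spin system on a graph $G$ counts weighted homomorphisms from $G$ to a fixed target $H$. A basic extremal problem is to determine
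\[
 m_d(H):=\sup_{G\ d\text{-regular}}\hom(G,H)^{1/v(G)}.
\]
Zhao conjectured that for each $d\ge3$ there is a finite list of $d$-regular graphs that contains a maximiser for every $H$. We disprove this for every $d\ge4$.

For every $d\ge5$, we further prove that no algorithm approximates $m_d(H)$ within a constant factor. Both results rest on an inequality for multivariate partition functions that singles out covering maps among all homomorphisms. The second also uses the undecidability theorem behind the disproof of the Aldous--Lyons conjecture.
\end{abstract}

\section{Introduction}

Homomorphism counts give a common language for independent sets, colourings, and spin systems. For a graph $H$ with nonnegative vertex weights $\lambda(\cdot)$ and edge weights $H(\cdot,\cdot)$, let
\[
 \hom(G,H):=\sum_{f\colon V(G)\to V(H)}\ \prod_{v\in V(G)}\lambda(f(v))\prod_{uv\in E(G)}H(f(u),f(v)).
\]
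Throughout, $G$ is a finite simple graph with $v(G)\ge1$ vertices. We write $m_d(H)$ for the supremum of $\hom(G,H)^{1/v(G)}$ over all $d$-regular $G$.

In the classical examples, the supremum is attained by a very small graph. For independent sets it is attained by $K_{d,d}$, by results of Kahn~\cite{Kah01} and Zhao~\cite{Zha10}. Sah, Sawhney, Stoner, and Zhao~\cite{SSSZ20} proved that it is attained by $K_{d,d}$ for proper colourings and by $K_{d+1}$ for ferromagnetic models. Extending a theorem of Galvin and Tetali~\cite{GT04} on bipartite graphs, they also proved that $K_{d,d}$ is optimal for \emph{every} $H$ if $G$ is required to be triangle-free.

Galvin~\cite{Gal13} conjectured that one of $K_{d,d}$ and $K_{d+1}$ is always optimal. This was disproved by Sernau~\cite{Ser18} for $d\ge4$ and by Cambie and Jooken~\cite{CJ23} for $d=3$. In view of Sernau's examples, Zhao proposed the following weaker statement in his survey~\cite[Section~2]{Zha17}.

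\begin{conjecture}[Zhao]\label{conj:zhao}
For every $d\ge3$, there is a finite set $\mathcal G_d$ of $d$-regular graphs such that every graph $H$, possibly with loops, satisfies
\[
 m_d(H)=\max_{G\in\mathcal G_d}\hom(G,H)^{1/v(G)}.
\]
\end{conjecture}

To our knowledge, this has not been decided for any $d\ge3$. Our first result shows that it fails for every $d\ge4$.

\begin{theorem}\label{thm:list}
Let $d\ge4$. There are infinitely many connected $d$-regular graphs $J$ with the following property: for some simple graph $H$,
\[
 \hom(J,H)^{1/v(J)}>\hom(G,H)^{1/v(G)}
\]
for every $d$-regular graph $G$ with $v(G)<v(J)$.
\end{theorem}

One might still hope for a list that depends on $H$ in an effective way, or for some other formula for $m_d(H)$. Our second result rules this out when $d\ge5$.

\begin{theorem}\label{thm:algorithm}
Let $d\ge5$ and $c\ge1$ be fixed. There is no algorithm that, given a simple graph $H$, outputs a rational number between $m_d(H)/c$ and $c\,m_d(H)$.
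\end{theorem}

In particular, no computable function of $v(H)$ bounds the order of the smallest $d$-regular $G$ with $\hom(G,H)^{1/v(G)}\ge m_d(H)/2$. Hatami and Norin~\cite{HN11} proved undecidability for inequalities in which the source graphs are fixed and the target varies. In Theorem~\ref{thm:algorithm} the roles are reversed.

Our approach resembles the work of Lee and Seo~\cite{LS26a}, continued in~\cite{LS26b}, on lower bounds for partition functions. They give each vertex its own fugacities, bound the resulting multivariate function by a product of local terms using vertex deletion, and combine local estimates by log-convexity. We use multivariate partition functions to build targets. Weights that vary over the vertices and edges of a graph can be stored in a single target, so Conjecture~\ref{conj:zhao} implies its own multivariate strengthening. Multivariate partition functions can also be multiplied, so local estimates for different models can be combined. This leaves enough freedom to reward one prescribed local structure and penalise all others.

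Two further ingredients have precedents. Sernau~\cite{Ser18} and Cambie and Jooken~\cite{CJ23} used tensor products of targets to exclude particular competitors, and the effect of triangles on nearly constant targets was exploited in~\cite{SSSZ20}. The proof of Theorem~\ref{thm:list} is self-contained. The proof of Theorem~\ref{thm:algorithm} uses one external result, Theorem~\ref{thm:tests} below, from~\cite{BCLV24,BCV25}.

\section{Multivariate models}\label{sec:models}

Fix $d\ge4$. All weights below are nonnegative rationals, and $\log$ denotes the logarithm to base~$2$.

A \emph{model} $M$ over a simple graph $J$ consists of a finite set $S_j$ of \emph{spins} with \emph{fugacities} $\lambda_j(s)$, $s\in S_j$, for each vertex $j$, together with a weight function $M_{ij}$ on $S_i\times S_j$ for each edge $ij$. Here $M_{ji}(t,s)=M_{ij}(s,t)$. Given a homomorphism $\phi\colon G\to J$, we call $\phi(v)$ the \emph{label} of $v$ and set
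\[
 Z_M(G,\phi):=\sum_{(s_v):\,s_v\in S_{\phi(v)}}\ \prod_{v\in V(G)}\lambda_{\phi(v)}(s_v)\prod_{uv\in E(G)}M_{\phi(u)\phi(v)}(s_u,s_v).
\]
The \emph{product} $MM'$ of two models over $J$ has pairs of spins as its spins, and its weights are the products of the corresponding weights. Thus $Z_{MM'}=Z_MZ_{M'}$.

Each model defines a loopless weighted graph $H_M$ on the disjoint union of the sets $S_j$, with weight zero between $S_i$ and $S_j$ whenever $ij\notin E(J)$. Then
\begin{equation}\label{eq:sum}
 \hom(G,H_M)=\sum_{\phi\colon G\to J}Z_M(G,\phi),
\end{equation}
where the sum is over homomorphisms and has at most $v(J)^{v(G)}$ terms. The usual random blow-up lets us pass from $H_M$ to a simple graph. We include the proof because the error has to be uniform in $G$.

\begin{lemma}\label{lem:simple}
Given a loopless weighted graph $H$, one can compute a simple graph $H'$ and a rational $\rho>0$ such that every $d$-regular graph $G$ satisfies
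\[
 \tfrac34\rho\hom(G,H)^{1/v(G)}\le\hom(G,H')^{1/v(G)}\le\tfrac54\rho\hom(G,H)^{1/v(G)}.
\]
\end{lemma}

\begin{proof}
Multiplying all vertex weights by $r$ and all edge weights by $t^2$ multiplies $\hom(G,H)^{1/v(G)}$ by $rt^d$. By rescaling and then duplicating vertices, we may assume that all vertex weights are $1$ and that all nonzero edge weights lie in $[\mu,1]$ for some $\mu\in(0,1]$.

Let $N\ge10d^2\mu^{-d-d^2}$ be large. Define $H'$ on $V(H)\times[N]$ by joining $(s,i)$ to $(t,j)$ independently with probability $H(s,t)$. By the Chernoff bound and a union bound, the following holds with positive probability: for each $s$ and each set $Y$ of at most $d$ vertices, the number of common neighbours of $Y$ in $\{s\}\times[N]$ is
\[
 (1\pm\tfrac1{10})\,N\prod_{(t,j)\in Y}H(s,t).
\]
Such $N$ and $H'$ can be found by exhaustive search.

Order $V(G)$ and fix a map $f\colon V(G)\to V(H)$ of positive weight. Let $\pi_v\ge\mu^d$ be the product of $H(f(u),f(v))$ over the earlier neighbours $u$ of $v$, so that the weight of $f$ is $\prod_v\pi_v$. We count the homomorphisms to $H'$ that project to $f$, choosing the images in order. Each $v$ has at least $0.9N\pi_v$ choices.

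For an upper bound, first specify the set $I$ of vertices that share both their image and a neighbour with an earlier vertex. A vertex in $I$ has at most $d^2\le(d^2\mu^{-d}/N)N\pi_v$ choices. Each of the at most $d|I|$ other vertices with a neighbour in $I$ has at most $N\le\mu^{-d}N\pi_v$ choices. For every remaining vertex, the earlier neighbours have distinct images, so there are at most $1.1N\pi_v$ choices. Summing over $I$ gives at most
\[
 \bigl(1.1N(1+d^2\mu^{-d-d^2}/N)\bigr)^{v(G)}\prod_v\pi_v\le(1.21N)^{v(G)}\prod_v\pi_v
\]
homomorphisms. No homomorphism projects to a map of weight zero, so summing over $f$ proves the lemma.
\end{proof}

\subsection{A gadget and its assemblies}

Let $p:=\lfloor d/2\rfloor$ and $q:=\lceil d/2\rceil$, so that $q\ge p\ge2$. The \emph{gadget} $Q$ consists of a clique on $A\sqcup B$, where $|A|=q$ and $|B|=p$, and two more vertices $x$ and $y$ with
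\[
 N(x)=A\cup\{y\}\qquad\text{and}\qquad N(y)=B\cup\{x\}.
\]
The vertices of $A\cup B$ have degree $d$, while $x$ and $y$ fall short of degree $d$ by $p-1$ and $q-1$, respectively. The following inequality, proved in Section~\ref{sec:rigidity}, is the main step towards both theorems.

\begin{lemma}\label{lem:rigid}
There is a model $R$ over $Q$ such that, for every connected graph $C$ of maximum degree at most $d$ and every homomorphism $\phi\colon C\to Q$,
\[
 Z_R(C,\phi)=1\ \text{ if $\phi$ is an isomorphism,}\qquad Z_R(C,\phi)\le2^{-v(C)}\ \text{ otherwise.}
\]
\end{lemma}

Call a simple bipartite graph $X$ a \emph{frame} if its left vertices have degree $p$ and its right vertices have degree $q$. Define $J(X)$ by taking a copy $Q_e$ of $Q$ for each $e\in E(X)$ and adding the following \emph{links} for distinct $e,e'\in E(X)$: join $x_e$ to $x_{e'}$ if $e$ and $e'$ share their left end, and join $y_e$ to $y_{e'}$ if they share their right end. Then $J(X)$ is simple and $d$-regular, and it is connected if $X$ is.

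Given permutations $\sigma_e$ of $[n]$ for $e\in E(X)$, the corresponding \emph{lift} $X'$ is the frame on $V(X)\times[n]$ in which, for each edge $e$ with left end $u$ and right end $v$, an edge $(e,i)$ joins $(u,i)$ to $(v,\sigma_e(i))$. Sending $Q_{(e,i)}$ to $Q_e$ defines a homomorphism $J(X')\to J(X)$, which we call the \emph{projection}. The frame $K_{p,q}$ contains a cycle, so assigning a cyclic shift to one edge and the identity to the others gives a connected $n$-fold lift of it for every $n$.

If $G$ is $d$-regular and $\phi\colon G\to J(X)$ is a homomorphism, call $v\in V(G)$ \emph{singular} if $\phi$ is not injective on $N(v)$. Let $\sing(\phi)$ be the number of singular vertices. At a nonsingular vertex $v$, the map $\phi$ is a bijection from $N(v)$ to $N(\phi(v))$.

\begin{proposition}\label{prop:cover}
Given a frame $X$ and a rational $\theta\in(0,1)$, one can compute a model $M$ over $J(X)$ such that
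\begin{enumerate}[(i)]
\item $Z_M(G,\phi)\le\theta^{\sing(\phi)}$ for every $d$-regular $G$ and every homomorphism $\phi\colon G\to J(X)$;
\item $Z_M(J(X'),\phi)=1$ whenever $X'$ is a lift of $X$ and $\phi$ is the projection.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose an integer $L$ that is a $pq$-th power and satisfies $L^{-1/d^2}\le\theta$. Then choose an integer $k$ with $2^{-k}L\le\theta$.

Let $M_1$ be the model that agrees with $R$ on each gadget and has weight $1$ on the links. Let $M_2$ have spin set $[L]$ at each $x_e$ and $y_e$, with constant fugacities $L^{-1/p}$ and $L^{-1/q}$, respectively, and a single spin of fugacity $1$ elsewhere. In $M_2$, a link has weight $1$ if its two spins agree and $0$ otherwise, and all other edges have weight $1$. Set $M:=M_1^kM_2$.

Fix $G$ and $\phi$, and delete from $G$ the edges that are mapped to links. Each remaining component is mapped into one gadget. Let $U$ be the set of vertices in those components that are not mapped isomorphically. By Lemma~\ref{lem:rigid}, $Z_{M_1}(G,\phi)\le2^{-|U|}$.

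Now consider the graph formed by the deleted edges on the vertices with labels of the form $x_e$ or $y_e$. A component $Y$ of this graph contributes $L^{1-|Y|/r}$ to $Z_{M_2}(G,\phi)$, where $r=p$ for labels $x_e$ and $r=q$ for labels $y_e$. If $Y$ avoids $U$, then $Y$ is $(r-1)$-regular. In that case, either $Y$ is a clique of order $r$ and contributes $1$, or $|Y|\ge r+1$ and
\[
 1-\frac{|Y|}{r}\le-\frac{|Y|}{r(r+1)}\le-\frac{|Y|}{d^2}.
\]
At most $|U|$ components meet $U$, and each of them contributes at most $L^{1-|Y|/d^2}$. Let $U'$ be the union of all the components except the cliques of order $r$ that avoid $U$. Then
\[
 Z_M(G,\phi)\le(2^{-k}L)^{|U|}L^{-|U'|/d^2}\le\theta^{|U|+|U'|}.
\]
Since $\phi$ is injective on cliques, every singular vertex lies in $U\cup U'$, which proves (i). For a projection, $U=U'=\emptyset$ and every factor equals $1$, which proves (ii).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:list}}

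Let $X$ be any connected frame and let $J:=J(X)$. There are infinitely many such graphs. Take $M$ from Proposition~\ref{prop:cover} with $\theta=(2v(J))^{-v(J)}$. By~\eqref{eq:sum}, $\hom(J,H_M)\ge Z_M(J,\id)=1$.

Suppose that $G$ is $d$-regular and $v(G)<v(J)$. If a homomorphism $G\to J$ had no singular vertex, then its image would be closed under taking neighbours and would thus be all of $V(J)$, which is impossible. Hence
\[
 \hom(G,H_M)\le v(J)^{v(G)}\theta\le2^{-v(G)}.
\]
Applying Lemma~\ref{lem:simple} to $H_M$ gives a simple graph $H$ with
\[
 \hom(G,H)^{1/v(G)}\le\tfrac58\rho<\tfrac34\rho\le\hom(J,H)^{1/v(J)}
\]
for all such $G$. \qed

\begin{remark}
Log-convexity shows that Conjecture~\ref{conj:zhao} predicts multivariate product inequalities similar in form to those of~\cite{LS26a}. Suppose that $\mathcal G_d$ exists, and fix a $d$-regular graph $J$. To each model $M$ over $J$ with positive weights, assign the vector with coordinates
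\[
 \frac{\log Z_M(G,\phi)}{v(G)}-\frac{\log Z_M(J,\id)}{v(J)},\qquad G\in\mathcal G_d,\quad\phi\colon G\to J.
\]
These vectors are closed under addition. Applying~\eqref{eq:sum} and Lemma~\ref{lem:simple} to high powers of $M$ shows that they avoid the open negative orthant, and hence so does their convex hull. A separating hyperplane then gives a probability vector $\alpha$ such that
\[
 Z_M(J,\id)^{1/v(J)}\le\prod_{G,\phi}Z_M(G,\phi)^{\alpha(G,\phi)/v(G)}
\]
for all such $M$.
\end{remark}

\section{Rigidity of the gadget}\label{sec:rigidity}

Throughout this section, $C$ is a graph of maximum degree at most $d$ and $\phi\colon C\to Q$ is a homomorphism. To prove Lemma~\ref{lem:rigid}, we first find models that reward certain short cycles. We then combine the cycle counts with vertex and edge counts to measure how far $\phi$ is from being an isomorphism.

\subsection{Models that count short cycles}

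For a triangle $\tau$ of $Q$, let $T_\tau$ be the number of triangles of $C$ that are mapped onto $\tau$. Fix $a\in A$ and $b\in B$, so that $xaby$ is a $4$-cycle in $Q$. A $4$-cycle of $C$ is \emph{rainbow} if it is mapped onto this cycle, and \emph{folded} if all its edges are mapped into $\{xa,ab,by\}$. Let $N_{\mathrm r}$ and $N_{\mathrm f}$ be the numbers of rainbow and folded $4$-cycles.

\begin{lemma}\label{lem:cycles}
Let $c\ge0$ and $\eta>0$.
\begin{enumerate}[(i)]
\item For each triangle $\tau$ of $Q$, there is a model $M$ over $Q$ such that $\log Z_M(Q,\id)\ge c-\eta$ and, for all $(C,\phi)$,
\[
 \log Z_M(C,\phi)\le cT_\tau+\eta v(C).
\]
\item There are a model $M$ over $Q$ and a constant $c'\ge0$ such that $\log Z_M(Q,\id)\ge c-\eta$ and, for all $(C,\phi)$,
\[
 \log Z_M(C,\phi)\le cN_{\mathrm r}+c'N_{\mathrm f}+\eta v(C).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the Ising model $I$ with spins $\pm1$ of fugacity $1/2$ and edge weights $I_{ij}(s,t)=1+w_{ij}st$, where $0\le w_{ij}\le1$. By the classical high-temperature expansion, obtained by multiplying out the edge weights, $Z_I(C,\phi)$ is the sum of
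\[
 \lambda_F:=\prod_{uv\in F}w_{\phi(u)\phi(v)}
\]
over the edge sets $F$ of $C$ in which all degrees are even.

Let $\mathcal P$ be the graph whose vertices are the nonempty connected sets $F$ of this kind, two being adjacent if they share a vertex. Then $Z_I(C,\phi)$ is the multivariate independence polynomial $Z_{\mathcal P}$ with fugacities $\lambda_F$. The deletion recurrence gives
\[
 Z_{\mathcal P}=Z_{\mathcal P\setminus F}+\lambda_FZ_{\mathcal P\setminus N[F]}\le(1+\lambda_F)Z_{\mathcal P\setminus F},
\]
where $N[\cdot]$ denotes a closed neighbourhood. Iterating this, we obtain
\begin{equation}\label{eq:polymer}
 \ln Z_I(C,\phi)\le\sum_{F\in V(\mathcal P)}\lambda_F.
\end{equation}
Each $F\in V(\mathcal P)$ has an Euler circuit, so at most $d^\ell v(C)$ of them have $\ell$ edges. Let $\varepsilon\le1/(2d)$ be a small positive rational.

For (i), set $w=\varepsilon$ on the edges of $\tau$ and $w=0$ elsewhere. Then $Z_I(Q,\id)=1+\varepsilon^3$, and the right-hand side of~\eqref{eq:polymer} is at most $\varepsilon^3T_\tau+2d^4\varepsilon^4v(C)$. Thus $M=I^k$ with $k=\lfloor c\varepsilon^{-3}\ln2\rfloor$ works once $\varepsilon$ is small enough.

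For (ii), set $w_{xa}=w_{ab}=w_{by}=\varepsilon$, $w_{xy}=\varepsilon^2$, and $w=0$ elsewhere. Then $Z_I(Q,\id)=1+\varepsilon^5$. Any $F$ with $\lambda_F>0$ is bipartite, so it is a $4$-cycle or has at least six edges. A $4$-cycle of positive weight that is neither rainbow nor folded has at least two edges mapped to $xy$, so its weight is at most $\varepsilon^6$. The right-hand side of~\eqref{eq:polymer} is therefore at most
\[
 \varepsilon^5N_{\mathrm r}+\varepsilon^4N_{\mathrm f}+(d^4+2d^6)\varepsilon^6v(C).
\]
For small $\varepsilon$, we may take $M=I^k$ with $k=\lfloor c\varepsilon^{-5}\ln2\rfloor$ and $c'=c/\varepsilon$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:rigid}}

\step{Local defects}
Write $n_S(v)$ for the number of neighbours of $v$ whose labels lie in $S$, omitting braces for singletons. We define six integer-valued functions on $V(C)$. If $\phi(v)\in A$, let
\[
 \delta_1(v):=\sum_{\substack{u\in N(v)\\ \phi(u)\in A}}\bigl(d-1-|N(u)\cap N(v)|\bigr),\qquad
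 \delta_2(v):=|A|-1-n_A(v),\qquad
 \delta_3(v):=|B|-n_B(v).
\]
If $\phi(v)\in B$, use the same definitions with $A$ and $B$ exchanged. If $\phi(v)=a$, let $\delta_4(v)$ be $1$ minus the number of rainbow $4$-cycles through $v$. Finally, let
\[
 (\delta_5(v),\delta_6(v)):=
 \begin{cases}
 (1-n_a(v),\ n_y(v)-1)&\text{if }\phi(v)=x,\\
 (1-n_b(v),\ n_x(v)-1)&\text{if }\phi(v)=y.
 \end{cases}
\]
All unspecified values are zero. Each $\delta_k$ is at least $-d^3$, and all six vanish for $(Q,\id)$.

\begin{claim}\label{clm:local}
Let $v\in V(C)$ and $1\le k\le6$.
\begin{enumerate}[(a)]
\item If $\delta_1,\dots,\delta_{k-1}$ vanish within distance $4$ of $v$, then $\delta_k(v)\ge0$.
\item If $\phi(v)\in A\cup B$ and $\delta_1,\delta_2,\delta_3$ vanish on $N[v]$, then $\phi$ is injective on $N(v)$.
\item If $\delta_1,\dots,\delta_6$ vanish within distance $4$ of $v$, then $\phi$ maps the component of $v$ isomorphically onto $Q$.
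\end{enumerate}
\end{claim}

\begin{proof}
We go through the functions in order. For $k\le3$ we assume $\phi(v)\in A$, as the case $\phi(v)\in B$ is symmetric. The degree bound gives $\delta_1(v)\ge0$.

If $\delta_1(v)=0$, then each neighbour $u$ of $v$ with label in $A$ satisfies $N[u]=N[v]$, and this set has size $d+1$. These neighbours form a clique together with $v$, so their labels are distinct and $\delta_2(v)\ge0$. If also $\delta_2(v)=0$, then this clique is mapped bijectively onto $A$, and we call it an \emph{$A$-block}. As $|A|\ge2$, its vertices have degree $d$ and a common closed neighbourhood. Distinct $A$-blocks are disjoint. We define $B$-blocks in the same way.

Suppose that $\delta_1$ and $\delta_2$ vanish on $N[v]$. Then the neighbours of $v$ with labels in $B$ form a union of $B$-blocks. Outside its own block, $v$ has exactly $|B|+1<2|B|$ neighbours, so there is at most one such $B$-block and $\delta_3(v)\ge0$. If $\delta_3(v)=0$, then there is exactly one, and the only remaining neighbour of $v$ has label $x$. This proves (b).

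Consequently, if $\phi(v)\in A\cup B$ and $\delta_1,\delta_2,\delta_3$ vanish within distance $2$ of $v$, then $v$ lies in a \emph{core}. By this we mean a clique formed by an $A$-block and a $B$-block. A core has exactly two outside neighbours, its \emph{terminals}: one has label $x$ and is joined to the $A$-block, and the other has label $y$ and is joined to the $B$-block. The vertex of the core with label $a$ lies in one rainbow $4$-cycle if the terminals are adjacent, and in none otherwise. This proves (a) for $k=4$. When $\delta_4$ also vanishes on the core, the core and its terminals are mapped isomorphically onto $Q$.

Next let $\phi(v)=x$, and suppose that $\delta_1,\dots,\delta_4$ vanish within distance $3$ of $v$. If $n_a(v)\ge2$, then $v$ is adjacent to two $A$-blocks and to a terminal with label $y$. Its degree is then at least $2q+1>d$, which is impossible.

Now let $\phi(v)=y$, and suppose that $\delta_1,\dots,\delta_4$ vanish within distance $4$ of $v$. If $n_b(v)\ge2$, then $v$ is a terminal of two disjoint cores. Their other terminals are adjacent to $v$, and they are distinct by the previous paragraph. The degree of $v$ is then at least $2p+2>d$, which is again impossible. This proves (a) for $k=5$. In either case, if moreover $\delta_5(v)=0$, then $v$ is a terminal of a core and is adjacent to the other terminal, so $\delta_6(v)\ge0$.

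Under the hypothesis of (c), we have shown that $v$ lies in a copy of $Q$ consisting of a core and its terminals. Both terminals are within distance $2$ of $v$, so their neighbours with labels in $A\cup B$ form unions of blocks. As $\delta_5$ and $\delta_6$ vanish at the terminals, each is adjacent to just one block and one further vertex. Hence no edge leaves this copy of $Q$.
\end{proof}

\step{Combining the defects}
Let $\beta:=(d+1)^4$, an upper bound on the size of a ball of radius $4$, and let $K:=(d^3+1)\beta$. Define
\[
 \Psi_0:=0\qquad\text{and}\qquad\Psi_k:=K\Psi_{k-1}+\sum_{v\in V(C)}\delta_k(v)\quad(1\le k\le6).
\]
Let $\nu_k$ be the number of vertices at which one of $\delta_1,\dots,\delta_k$ is nonzero, with $\nu_0=0$. We show by induction that $\Psi_k\ge\nu_k$.

Let $U$ be the set of vertices within distance $4$ of a vertex counted by $\nu_{k-1}$, so that $|U|\le\beta\nu_{k-1}$. By Claim~\ref{clm:local}(a), $\delta_k$ is nonnegative outside $U$, and it is at least $1$ at every vertex outside $U$ that is counted by $\nu_k$. Therefore
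\[
 \sum_v\delta_k(v)\ge(\nu_k-|U|)-d^3|U|\ge\nu_k-K\nu_{k-1},
\]
which completes the induction. In particular, Claim~\ref{clm:local}(c) gives
\begin{equation}\label{eq:gap}
 \Psi_6\ge v(C)/\beta\qquad\text{if $C$ is connected and $\phi$ is not an isomorphism.}
\end{equation}

We also need to bound $N_{\mathrm f}$. A folded $4$-cycle $v_1v_2v_3v_4$ is mapped into the path $xaby$, so two opposite vertices, say $v_1$ and $v_3$, have the same label. If neither $v_2$ nor $v_4$ has label $a$ or $b$, then both have label $x$ or both have label $y$, and $v_1$ has label $a$ or $b$. In all cases, the cycle contains a vertex with label $a$ or $b$ that has two equally labelled neighbours. By Claim~\ref{clm:local}(b), there are at most $(d+1)\nu_3$ such vertices, so
\begin{equation}\label{eq:folded}
 N_{\mathrm f}\le d^3(d+1)\nu_3\le K\Psi_3.
\end{equation}

\step{Construction of the model}
Let $t$ be the number of triangles of $Q$, and let $\eta:=1/(4\beta(t+1))$. First take the model and the constant $c'$ given by Lemma~\ref{lem:cycles}(ii) for $c=K^2$. Then fix an integer $\Lambda\ge Kc'$. By the definitions of the $\delta_k$,
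\[
 -\Psi_6-\Lambda\Psi_3=E+\sum_\tau c_\tau T_\tau+K^2N_{\mathrm r},
\]
where the coefficients $c_\tau$ are nonnegative, and $E$ is an integer linear combination of the numbers of vertices and edges of $C$ with given labels. None of the coefficients depends on $(C,\phi)$.

The function $2^E$ is the partition function of a model with one spin per label. Let $R_0$ be the product of this model, the model already chosen, and the models given by Lemma~\ref{lem:cycles}(i) for each $\tau$ with $c=c_\tau$. By~\eqref{eq:folded},
\[
 \log Z_{R_0}(C,\phi)\le-\Psi_6-\Lambda\Psi_3+c'N_{\mathrm f}+\frac{v(C)}{4\beta}\le-\Psi_6+\frac{v(C)}{4\beta}.
\]
For $(Q,\id)$ we have $\Psi_3=\Psi_6=0$ and $T_\tau=N_{\mathrm r}=1$, so $\log Z_{R_0}(Q,\id)\ge-1/(4\beta)$.

Obtain $R_1$ from $R_0$ by dividing the fugacities at $x$ by $Z_{R_0}(Q,\id)$. Then $Z_{R_1}(C,\phi)=1$ if $\phi$ is an isomorphism. If $C$ is connected and $\phi$ is not an isomorphism, then~\eqref{eq:gap} gives
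\[
 \log Z_{R_1}(C,\phi)\le-\Psi_6+\frac{v(C)}{2\beta}\le-\frac{v(C)}{2\beta}.
\]
Thus $R:=R_1^{2\beta}$ has the required properties. \qed

\section{Subgroup tests}\label{sec:tests}

Proposition~\ref{prop:cover} essentially restricts the maximisation to lifts of a chosen frame. As lifts are described by permutations, this connects $m_d(H)$ with the following problem.

A \emph{subgroup test} consists of a finite set $S$, a finite set $W$ of nontrivial reduced words in the free group on $S$, and a function $D\colon2^W\to[0,1]\cap\mathbb Q$. A tuple $\sigma=(\sigma_s)_{s\in S}$ of permutations of $[n]$ defines a right action $i\mapsto i\cdot w$ of the free group. Let
\[
 \val(\sigma):=\frac1n\sum_{i=1}^nD\bigl(\{w\in W:i\cdot w=i\}\bigr).
\]
The \emph{sofic value} $\omega$ of the test is the supremum of $\val(\sigma)$ over all $n$ and $\sigma$. The next theorem is due to Bowen, Chapman, Lubotzky, and Vidick~\cite{BCLV24} and Bowen, Chapman, and Vidick~\cite{BCV25}. They present a test as a finite distribution over $\{0,1\}$-valued functions of the stabiliser of a point, and $D$ is the average of these functions.

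\begin{theorem}[\cite{BCLV24,BCV25}]\label{thm:tests}
There is no algorithm that, given a subgroup test and a rational $\varepsilon>0$, approximates its sofic value with additive error at most $\varepsilon$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:algorithm}]
Let $(S,W,D)$ be a subgroup test. Let $\kappa$ be a positive integer, chosen later, such that $\kappa D$ is integer-valued, and let $L:=4^\kappa$.

\step{Detecting fixed points}
Given permutations $\sigma$ of $[n]$, choose independent uniform symbols $z_w(i)\in[L]$ for $w\in W$ and $i\in[n]$. Let
\[
 P_i:=\{w\in W:z_w(i\cdot w^{-1})=z_w(i)\}\qquad\text{and}\qquad Y(\sigma):=\mathbb E\prod_{i=1}^n2^{\kappa D(P_i)}.
\]
We claim that
\begin{equation}\label{eq:Y}
 \bigl|\log Y(\sigma)-\kappa n\val(\sigma)\bigr|\le|W|n.
\end{equation}
The set $P_i$ contains every word of $W$ that fixes $i$, and it contains some other word with probability at most $|W|/L$. As $\kappa\le L$, Jensen's inequality gives the lower bound on $\log Y(\sigma)$.

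For the upper bound, let $I_w$ be the set of all $i$ with $w\in P_i$ and $i\cdot w\ne i$. These sets are independent for different $w$, so
\[
 Y(\sigma)\le2^{\kappa n\val(\sigma)}\prod_{w\in W}\mathbb E\,2^{\kappa|I_w|}.
\]
For a set $I$ of points not fixed by $w$, the equations $z_w(i\cdot w^{-1})=z_w(i)$, $i\in I$, form disjoint paths and cycles, and each cycle has length at least $2$. At least half of the equations are thus independent, so $\mathbb P(I_w=I)\le L^{-|I|/2}=2^{-\kappa|I|}$. Hence $\mathbb E\,2^{\kappa|I_w|}\le2^n$, which proves~\eqref{eq:Y}.

\step{Encoding words as walks}
Since $d\ge5$, we have $pq-p-q\ge1$. A connected $k$-fold lift of $K_{p,q}$ therefore has $k(pq-p-q)+1>k$ edges outside any spanning tree. Choose a connected frame $X$, a spanning tree of $X$, and distinct edges $e_s$, $s\in S$, outside this tree. Let $J:=J(X)$.

The gadgets of the tree edges induce a connected subgraph $J_0$ of $J$. Fix $o\in V(J_0)$. Every vertex of $X$ meets a tree edge, so for each $s\in S$ there is a closed walk $\gamma_s$ at $o$ that runs inside $J_0$, steps to $x_{e_s}$, then to $y_{e_s}$, and then returns to $o$ inside $J_0$. For $w\in W$, concatenate these walks and their reverses according to $w$. This gives a closed walk $\gamma_w(0),\dots,\gamma_w(\ell_w)$ at $o$.

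We define a model $T$ over $J$. A spin at $j$ is a tuple of symbols from $[L]$, indexed by the pairs $(w,t)$ with $\gamma_w(t)=j$. An edge $jj'$ has weight $1$ if the symbols indexed by $(w,t)$ and $(w,t+1)$ agree whenever $\{\gamma_w(t),\gamma_w(t+1)\}=\{j,j'\}$, and weight $0$ otherwise. A spin at $o$ has fugacity $L^{-|W|}2^{\kappa D(P)}$, where $P$ is the set of words $w$ for which the symbols indexed by $(w,0)$ and $(w,\ell_w)$ agree. All other fugacities are $1$.

Given $\sigma$, let $X_\sigma$ be the lift of $X$ with permutation $\sigma_s$ on $e_s$ and the identity on all other edges. In $J(X_\sigma)$, the walk over $\gamma_w$ that starts at the $i$-th copy of $o$ ends at the $(i\cdot w)$-th copy, and the edge weights of $T$ carry its initial symbol unchanged to its end. Hence, for the projection $\phi$,
\begin{equation}\label{eq:complete}
 Z_T(J(X_\sigma),\phi)=Y(\sigma).
\end{equation}

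\step{Arbitrary homomorphisms}
Let $G$ be $d$-regular, let $\phi\colon G\to J$ be a homomorphism, and write $m:=\sing(\phi)$. We claim that
\begin{equation}\label{eq:sound}
 Z_T(G,\phi)\le c_0^{\,m}\,2^{(\kappa\omega+|W|)v(G)/v(J)}
\end{equation}
for an integer $c_0\ge2$ that can be computed from the test and $\kappa$.

Identify $\phi^{-1}(o)$ with $[n]$. If some walk from $i$ to $i'$ is mapped onto $\gamma_s$ and uses only nonsingular vertices, set $\sigma_s(i):=i'$. Such a walk is determined by either of its ends, so $\sigma_s$ is a partial injection. Extend it arbitrarily to a permutation of $[n]$.

A spin configuration on $G$ assigns a symbol to each \emph{variable} $(v,w,t)$ with $\phi(v)=\gamma_w(t)$. A \emph{strand} is a sequence of variables $(v_t,w,t)$, $0\le t\le\ell_w$, in which $v_0\dots v_{\ell_w}$ is a walk through nonsingular vertices. Distinct strands are disjoint, and each satisfies $v_{\ell_w}=v_0\cdot w$. Let $\ell:=\sum_w(\ell_w+1)$. If $(v,w,t)$ lies on no strand, then following $\gamma_w$ forwards and backwards from $v$ shows that $v$ is within distance $\ell$ of a singular vertex. Thus at most $c_1m$ variables lie on no strand, where $c_1:=\ell(d+1)^\ell$.

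A configuration of nonzero weight is constant on each strand. Once the symbols $z_w(i)$ at the variables $(i,w,0)$ are fixed, there are therefore at most $L^{c_1m}$ such configurations. In each of them, the fugacity at $i$ equals $L^{-|W|}2^{\kappa D(P_i)}$ for all but at most $c_1m$ values of $i$. By~\eqref{eq:Y}, and with $Y(\sigma)=1$ if $n=0$,
\[
 Z_T(G,\phi)\le(2^\kappa L)^{c_1m}\,Y(\sigma)\le(2^\kappa L)^{c_1m}\,2^{(\kappa\omega+|W|)n}.
\]
For $jj'\in E(J)$, counting the edges of $G$ that are mapped to $jj'$ gives
\[
 |\phi^{-1}(j)|-m\le|\phi^{-1}(j')|+dm.
\]
As $J$ is connected, it follows that $n\le v(G)/v(J)+(d+1)v(J)m$. Since $\omega\le1$, we obtain~\eqref{eq:sound} with
\[
 c_0:=(2^\kappa L)^{c_1}\,2^{(\kappa+|W|)(d+1)v(J)}.
\]

\step{The reduction}
Take $M$ from Proposition~\ref{prop:cover} with $\theta=1/c_0$, and let $H:=H_{MT}$. By~\eqref{eq:sum}, \eqref{eq:sound}, and Proposition~\ref{prop:cover}(i), every $d$-regular $G$ satisfies
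\[
 \hom(G,H)^{1/v(G)}\le v(J)\,2^{(\kappa\omega+|W|)/v(J)}.
\]
By~\eqref{eq:Y}, \eqref{eq:complete}, and Proposition~\ref{prop:cover}(ii), the graph $G=J(X_\sigma)$, which has $n\,v(J)$ vertices, satisfies
\[
 \hom(G,H)^{1/v(G)}\ge2^{(\kappa\val(\sigma)-|W|)/v(J)}.
\]
Taking the supremum over $\sigma$, we conclude that
\[
 \bigl|v(J)\log m_d(H)-\kappa\omega\bigr|\le|W|+v(J)\log v(J).
\]

Suppose that some algorithm approximates $m_d$ within a factor $c$ on simple graphs. By Lemma~\ref{lem:simple}, we can then approximate $m_d(H)$ within a factor $2c$. This determines $\omega$ with error at most
\[
 \frac{|W|+v(J)\log(2c\,v(J))}{\kappa}.
\]
The graph $J$ does not depend on $\kappa$, so a large enough $\kappa$ makes this error smaller than any given $\varepsilon$. This contradicts Theorem~\ref{thm:tests}.
\end{proof}

\section{Concluding remarks}

\paragraph{Cubic graphs.} We do not decide Conjecture~\ref{conj:zhao} for $d=3$. Our gadget needs two disjoint blocks, each with at least two vertices, inside a clique of order $d$, so the construction has no direct cubic analogue.

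\paragraph{Computability for $d=4$.} When $d=4$, every connected frame is a cycle, and its lifts encode only one permutation. The reduction in Section~\ref{sec:tests} therefore does not apply. It would be interesting to know whether $m_4(H)$ is computable despite Theorem~\ref{thm:list}.

\paragraph{Existence of a maximiser.} Theorem~\ref{thm:algorithm} shows that maximisers, if they always exist, cannot be bounded in size by a computable function of $v(H)$ when $d\ge5$. It does not exhibit a target for which the supremum is not attained, and we leave the existence of such a target as an open question.

\end{document}
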